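\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,top=3cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{hypo}[thm]{Hypothesis}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\SP}{\mathbb{S}^2}
\newcommand{\pD}{\partial D}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jp}{\langle p\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\title[Relaxation of a collisionless plasma by thermal walls]{Relaxation of a collisionless plasma by thermal walls: the Vlasov--Maxwell system with large data}
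\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the large time behaviour of the relativistic Vlasov--Maxwell system in a perfectly conducting three-dimensional vessel, whose wall absorbs particles and emits new ones at a fixed temperature. There are no collisions, and the wall reflects all radiation. For any number of species and for data of any size, with no symmetry, we prove that the electromagnetic field approaches the set of steady fields, and that the particles approach the Boltzmann law on the orbits that meet the wall. For one species in a ball that is small compared with the Debye length, we deduce that all solutions converge to the thermal equilibrium. For a neutral plasma in any simply connected vessel, we deduce that the equilibrium is asymptotically stable, without any regularity assumption. An example shows that a large limit can be magnetized. The main point is that the fast particles emitted by the wall measure the light ray transform of the electric field.
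\end{abstract}

\maketitle

\section{Introduction}

We consider a collisionless gas of charged particles in a metallic vessel, and we ask whether the contact with the wall is enough to drive it to a steady state. The vessel is a bounded domain $D\subset\RR^3$, with inward unit normal $n_x$ at $x\in\pD$. There are $N\geq1$ species, with masses $m_a$ and charges $e_a$. In units where the speed of light and the temperature of the wall equal $1$, we set, for a momentum $p\in\RR^3$,
\[
\gamma_a(p)=\sqrt{m_a^2+|p|^2},\qquad v_a(p)=\frac{p}{\gamma_a(p)},\qquad M_a(p)=\frac{e^{-\gamma_a(p)}}{\int_{\RR^3}e^{-\gamma_a}},\qquad \mu_a=\lambda_aM_a .
\]
The distribution functions $f_a(t,x,p)$ and the electromagnetic field $F=(E,B)$ solve
\begin{equation}\label{VM}
\left\{
\begin{aligned}
&\partial_tf_a+v_a\cdot\nabla_xf_a+e_a(E+v_a\times B)\cdot\nabla_pf_a=0, &&x\in D,\\
&\partial_tE=\curl B-j,\quad \partial_tB=-\curl E,\quad \dv E=\rho,\quad \dv B=0, &&x\in D,\\
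&f_a(t,x,p)=\alpha(x)\mu_a(p)+(1-\alpha(x))f_a(t,x,\CR_xp), &&x\in\pD,\ p\cdot n_x>0,\\
&E\times n_x=0,\quad B\cdot n_x=0, &&x\in\pD,
\end{aligned}
\right.
\end{equation}
with initial data $(f_a^0,F^0)$. Here $\rho=\sum_ae_a\int f_a\,dp$, $j=\sum_ae_a\int v_af_a\,dp$ and $\CR_xp=p-2(p\cdot n_x)n_x$.

A particle reaching $x\in\pD$ is absorbed with probability $\alpha(x)$ and is specularly reflected otherwise. The wall also emits particles, with the relativistic Maxwellian law. This is Maxwell's boundary condition for a hot emitting wall, whose densities $\lambda_a$ are prescribed. For the field, the wall is a perfect mirror.

We work under the following assumptions, where $G=D\times\RR^3$.

\begin{hypo}\label{Hyp}\
\begin{itemize}
\item $D$ is open, bounded and connected, and $\pD$ is smooth and connected.
\item $\alpha:\pD\to[\alpha_0,1]$ is measurable, with $\alpha_0>0$. For all $a$, $m_a>0$, $e_a\neq0$ and $\lambda_a>0$.
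\item There is $K\geq\max_a\|\mu_a\|_\infty$ such that $0\leq f_a^0\leq K$, and $\int_G\gamma_af_a^0<\infty$. The field $F^0\in L^2(D)$ satisfies $\dv E^0=\rho^0$, $\dv B^0=0$ and $B^0\cdot n_x=0$.
\end{itemize}
\end{hypo}

Formally, the free energy
\begin{equation}\label{Free}
\CF=\sum_a\int_G\Big(f_a\log\frac{f_a}{\mu_a}-f_a+\mu_a\Big)dx\,dp+\frac12\int_D|F|^2dx
\end{equation}
is non-increasing. Its dissipation only involves the traces of the $f_a$ on the wall. It contains no information on the interior of the vessel, and none on the field.

\subsection{Main results}

We use a class of global weak solutions, which we call \emph{layered}, see Definition \ref{DefSol}. It is stable under weak limits and contains the solutions with Lipschitz field. A \emph{steady state} is a bounded time-independent solution of \eqref{VM} with finite energy such that $f_a=\mu_a$ on the whole of $\pD\times\RR^3$, see Definition \ref{DefSteady}. For a static field in $W^{1,4}(D)$, the \emph{trapped set} $\CT_a\subset G$ consists of the points whose orbit, for a particle of species $a$, stays in $\bar D$ at all times.

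\begin{thm}\label{Main}
Under Hypothesis \ref{Hyp}, there exists a global layered solution to \eqref{VM}. Consider any such solution and any sequence $t_k\to\infty$. There exist a subsequence and a steady state, whose field $F_*=(-\nabla\phi_*,B_*)$ belongs to $W^{1,4}(D)$, with $\phi_*=0$ on $\pD$, such that
\begin{enumerate}[a)]
\item $F(t_k+s)\to F_*$ weakly in $L^2(D)$, uniformly for $s$ in bounded sets;
\item for all $a$, $f_a(t_k)\to\mu_ae^{-e_a\phi_*}$ strongly in $L^1(G\setminus\CT_a)$, where $\CT_a$ is the trapped set of $F_*$.
\end{enumerate}
\end{thm}

In particular, $\sup_{|s|\leq T}\|F(t+s)-F(t)\|_{H^{-1}(D)}\to0$ as $t\to\infty$, for every $T$. So no oscillation of the plasma and no electromagnetic mode of the cavity survives in the weak limit. The emission is essential: if all the $\lambda_a$ were zero, a mode of the empty cavity would be a periodic solution.

We identify the limit in two situations. In the first one the data are arbitrary. For one species we drop the index $a$, and we denote by $\phi_\lambda$ the unique solution of the Poisson--Boltzmann equation
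\begin{equation}\label{PB}
-\Delta\phi_\lambda=e\lambda\exp(-e\phi_\lambda)\ \text{ in }D,\qquad\phi_\lambda=0\ \text{ on }\pD .
\end{equation}

\begin{thm}\label{Ball}
For every $m>0$ there is $c(m)>0$ with the following property. Assume Hypothesis \ref{Hyp}, with one species of mass $m$, in a ball of radius $R$, and assume that $e^2\lambda R^2\leq c(m)$. Then every layered solution satisfies, as $t\to\infty$,
\[
f(t)\to\mu\exp(-e\phi_\lambda)\ \text{ in }L^1(G),\qquad F(t)\to(-\nabla\phi_\lambda,0)\ \text{ weakly in }L^2(D).
\]
\end{thm}

The condition compares $R$ with the Debye length $(e^2\lambda)^{-1/2}$ of the emitted gas. It does not involve the initial data, whose mass, energy and supremum can be as large as one wishes. In the second situation, the shape of the vessel and the densities $\lambda_a$ are free.

\begin{thm}\label{Neutral}
Assume Hypothesis \ref{Hyp}, with $D$ simply connected and $\sum_ae_a\lambda_a=0$. There is $\epsilon_0>0$, depending on the data only through $K$, such that if $\CF(0)\leq\epsilon_0$, then every layered solution satisfies, as $t\to\infty$,
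\[
f_a(t)\to\mu_a\ \text{ in }L^1(G)\ \text{ for all }a,\qquad F(t)\to0\ \text{ weakly in }L^2(D).
\]
\end{thm}

The next example shows that the set of steady states in Theorem \ref{Main} cannot be replaced by the thermal equilibrium. It also shows that Theorem \ref{Ball} fails with charges of both signs, and that Theorem \ref{Neutral} fails for large data.

\begin{prop}\label{Example}
Let $D$ be the unit ball, $N=2$, $m_1=m_2$, $e_1=-e_2=1$ and $\lambda_1=\lambda_2>0$. There exists a time-independent layered solution with $E=0$ and $B\neq0$.
\end{prop}

\subsection{Bibliography and discussion}

For a gas of neutral particles, relaxation by the wall is well understood. Aoki and Golse \cite{AG} and Kuo, Liu and Tsai \cite{KLT} obtained polynomial rates in symmetric vessels. Bernou and Fournier \cite{BF}, whose paper is our starting point, treated all $C^2$ domains and Maxwell's boundary condition by coupling two particles at the wall, see also Bernou \cite{Ber}. These problems are linear, and the orbits are known. For charged particles the orbits depend on the solution, and the field can keep particles away from the wall forever.

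The closest work on large data is that of Ben Abdallah and Dolbeault \cite{BD00,BD03}, on the Vlasov--Poisson system with injection at the boundary. They use the free energy to show that the large time limits have a prescribed trace on the whole boundary, and we follow them up to that point. Without collisions, they identify such a limit as the stationary solution in dimension one, under strong regularity assumptions. In the perturbative regime, asymptotic stability is known in a half-space with gravity, by Kim \cite{Kim} for the Vlasov--Poisson system and by Jang and Kim \cite{JK} for the Vlasov--Maxwell system. Plasma sheaths are studied by Suzuki, Takayama and Zhang \cite{STZ} and by Badsi \cite{Bad}.

Global weak solutions of the Vlasov--Maxwell system are due to DiPerna and Lions \cite{DL}, see also Rein \cite{Rein}, and to Guo \cite{Guo} in a conducting vessel. Global regularity for one species in the whole space is the subject of the recent preprint \cite{OAI}, which we do not use. Small solutions in the whole space decay by dispersion, see Glassey and Strauss \cite{GS87}, a mechanism that is absent in a cavity. On the torus, the electrostatic Landau damping of Mouhot and Villani \cite{MV} requires smooth perturbations, and it fails at low regularity by Lin and Zeng \cite{LZ}.

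To the best of our knowledge, Theorems \ref{Main} and \ref{Ball} are the first results of relaxation for large solutions of the collisionless Vlasov--Maxwell system in a bounded domain, and Theorem \ref{Neutral} is the first result of nonlinear asymptotic stability in this setting.

Let us also say what we do not prove. We obtain no rate, and the convergence of the field is only weak. The limit in Theorem \ref{Main} might depend on the subsequence. We do not know whether Theorem \ref{Ball} holds for all $\lambda$, or in all convex vessels. Finally, we do not treat the mass-preserving diffuse wall of \cite{BF}, for which we have no $L^\infty$ bound.

\subsection{Strategy for the proof and plan of the paper}

In Section \ref{SecWeak}, we define and construct layered solutions. The field is only in $L^2$, so that there are no characteristics. Instead we transport each level set of $f_a$, in the sense of Young measures. A similar use of Young measures is made by Ars\'enio and Saint-Raymond \cite{ASR}.

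Section \ref{SecRay} contains the central argument. In a large time limit, each level set of $f_a$ has the same trace on the wall for incoming and for outgoing particles, namely a ball $\{|p|<R\}$. Hence a particle of momentum $R$ leaves the vessel with the energy it had when it entered. For large $R$ it follows a light ray, so the work of $E$ along every light ray vanishes. This forces $E$ to be static. That fast particles measure line integrals of a field is a classical idea of inverse scattering, see Novikov \cite{Nov} and Jollivet \cite{Jol}, and Lai, Li and Sun \cite{LLS} for a Vlasov--Poisson model. Our inversion of the light ray transform is the Fourier argument of Stefanov \cite{Ste} and Salazar \cite{Sal}.

In Section \ref{SecSteady}, we prove that steady states of finite energy are regular, and we conclude the proof of Theorem \ref{Main}. The energy only gives $\rho\in L^{4/3}$ and $F\in L^{12/5}$, so that the total force is not even known to be finite. We combine a Morawetz multiplier, in the spirit of Glassey and Strauss \cite{GS84}, with a potential estimate of Hedberg's type \cite{Hed}.

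In Section \ref{SecEq}, we exclude trapped particles in the two cases above, and we build the example. The proof of Theorem \ref{Ball} relies on a virial identity and on a comparison between the magnetic pressure and the electric tension on a sphere.

\section{Weak solutions}\label{SecWeak}

We write $\partial G=\pD\times\RR^3$, $\partial_\pm G=\{(x,p)\in\partial G:\pm p\cdot n_x<0\}$, $\jp=\sqrt{1+|p|^2}$ and
\[
L_a=\partial_t+v_a\cdot\nabla_x+e_a(E+v_a\times B)\cdot\nabla_p .
\]
Integrals are taken with respect to the Lebesgue or the surface measure. Unless otherwise stated, $C$ may depend on $D$, $K$ and the parameters $m_a,e_a,\lambda_a$. We recall that if $0\leq g\leq K$ and $k>0$, then
\begin{equation}\label{Interp}
\int g\,dp\leq C\Big(\int\jp^kg\,dp\Big)^{3/(k+3)} .
\end{equation}

We introduce a variable $\xi\in(0,K)$ for the values of $f_a$, and we set $\bar\chi_a(p,\xi)=\one_{\{\xi<\mu_a(p)\}}$. For $\chi:(0,K)\to[0,1]$, we define
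\begin{equation}\label{DefS}
S_a[\chi]=\int_0^K|\chi-\bar\chi_a|\,\Big|\log\frac{\xi}{\mu_a}\Big|\,d\xi=\mu_a+\int_0^K\chi\log\frac\xi{\mu_a}\,d\xi .
\end{equation}
This is a non-negative affine function of $\chi$. When $\chi=\one_{\{\xi<f\}}$, it equals $f\log(f/\mu_a)-f+\mu_a$. Keeping only the values $\xi>e^{\gamma_a/2}\mu_a$ in the first integral, we find
\begin{equation}\label{Kin}
\gamma_a\int_0^K\chi\,d\xi\leq2S_a[\chi]+\gamma_ae^{\gamma_a/2}\mu_a ,
\end{equation}
and the last term is integrable in $p$.

\begin{defi}\label{DefSol}
A layered solution consists of a weakly continuous map $F:[0,\infty)\to L^2(D)$ with $F(0)=F^0$, of weakly-$*$ continuous maps $\chi_a:[0,\infty)\to L^\infty(G\times(0,K))$, and of traces $\chi_a^\partial\in L^\infty((0,\infty)\times\partial G\times(0,K))$. The functions $\chi_a$ and $\chi_a^\partial$ take their values in $[0,1]$ and, with $f_a=\int_0^K\chi_a\,d\xi$, the following holds.
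\begin{enumerate}[i)]
\item For all $\varphi\in C_c^\infty([0,\infty)\times\bar D\times\RR^3\times(0,K))$,
\[
\int\chi_aL_a\varphi=-\int_{G\times(0,K)}\one_{\{\xi<f_a^0\}}\varphi(0,\cdot)-\int\chi_a^\partial\,\varphi\,(v_a\cdot n_x).
\]
\item For $(x,p)\in\partial_-G$, $\chi_a^\partial(t,x,p,\xi)=\alpha(x)\bar\chi_a(p,\xi)+(1-\alpha(x))\chi_a^\partial(t,x,\CR_xp,\xi)$.
\item For all vector fields $W\in C_c^\infty(D)$ and $W'\in C^\infty(\bar D)$,
\[
\frac d{dt}\int_DE\cdot W=\int_DB\cdot\curl W-\int_Dj\cdot W,\qquad\frac d{dt}\int_DB\cdot W'=-\int_DE\cdot\curl W' .
\]
Moreover $\dv E=\rho$ in $D$, and $\int_DB\cdot\nabla\varphi=0$ for all $\varphi\in C^\infty(\bar D)$.
\item For all $t\geq0$, $\CF(t)+\int_0^t\CD(s)\,ds\leq\CF(0)$, where
\[
\CF=\sum_a\int_GS_a[\chi_a]+\frac12\|F\|_2^2,\qquad\CD=\sum_a\int_{\partial_+G}\alpha\,S_a[\chi_a^\partial]\,|v_a\cdot n_x| .
\]
\end{enumerate}
\end{defi}

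Integrating i) and ii) in $\xi$, we see that $(f_a,F)$ solves \eqref{VM} in the usual weak sense. The number $\CF(0)$ is given by \eqref{Free}, and it is finite under Hypothesis \ref{Hyp}. By \eqref{Kin} and \eqref{Interp}, the kinetic energy and the $L^{4/3}$ norms of $\rho$ and $j$ are bounded uniformly in time.

\begin{lemma}\label{Linear}
Let $F$ be a given field, bounded and Lipschitz in $x$ on bounded time intervals. Then i) and ii) have a unique solution. It satisfies $\int_Gf_a(t)\leq\int_Gf_a^0+Ct$, with $C$ independent of $F$, and
\[
\sum_a\int_GS_a[\chi_a(t)]+\int_0^t\CD=\sum_a\int_GS_a[\chi_a(0)]+\int_0^t\!\!\int_Dj\cdot E .
\]
\end{lemma}

\begin{proof}
The problem with a prescribed incoming trace is solved by characteristics, see \cite{BP,Guo}. Condition ii) is then a fixed point problem for this trace, with contraction factor $1-\alpha_0$ in $L^\infty$, and it preserves the bounds $0\leq\chi_a\leq1$.

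We use the test functions $1$ and $\log(\xi/\mu_a)$, with radial cut-offs in $p$. These cut-offs can be removed because $F$ is bounded. The first choice gives the bound on the mass. For the second one, we note that $L_a\log(\xi/\mu_a)=e_av_a\cdot E$ and that $\int\mu_a\,v_a\cdot n_x\,dp=0$. Since $S_a$ is affine and $S_a[\bar\chi_a]=0$, the value of $S_a[\chi_a^\partial]$ at $(x,p)\in\partial_-G$ is $1-\alpha(x)$ times its value at $(x,\CR_xp)$. The boundary terms thus add up to $-\CD$.
\end{proof}

\begin{rmk}
A bounded weak solution of \eqref{VM} whose field is Lipschitz on bounded time intervals is layered. Indeed, let $\chi_a$ be given by Lemma \ref{Linear}. Then $f_a=\int\chi_a\,d\xi$ by uniqueness for the linear problem, and iv) follows from Poynting's identity.
\end{rmk}

Let $J_kW$ be the restriction to $D$ of $\varrho_k*(W\one_D)$, where $(\varrho_k)_{k\geq1}$ are even mollifiers. The \emph{regularized system} is obtained by replacing $F$ by $J_kF$ in $L_a$ and $j$ by $J_kj$ in iii), and by dropping the constraint $\dv E=\rho$.

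\begin{lemma}\label{Compact}
Let $(\chi_a^k,F^k)$ solve the equations in i), ii) and iii), or their regularized versions with index $k$, on intervals increasing to $I$. Assume that the free energies are uniformly bounded. Then, along a subsequence, $\chi_a^k(t)\to\chi_a(t)$ weakly-$*$ and $F^k(t)\to F(t)$ weakly, locally uniformly in $t\in I$, and the traces converge weakly-$*$. The limit solves the evolution equations in i), ii) and iii). The quantities $\CF(t)$ and $\int\CD\,dt$ are lower semi-continuous along this subsequence.
\end{lemma}

\begin{proof}
The equations give equicontinuity in time for the weak topologies, whence the convergences. By \eqref{Kin} and \eqref{Interp}, $\rho^k$ and $j^k$ converge weakly in $L^{4/3}$ to the moments of the limit. The lower semi-continuity holds because the integrand in \eqref{DefS} is non-negative and affine in $\chi$.

Only the force term is nonlinear, and it suffices to consider test functions $\varphi_1(t,x)\varphi_2(p)\varphi_3(\xi)$. The functions $g^k=\int\chi_a^k\varphi_3\,d\xi$ are uniformly bounded, and $(\partial_t+v_a\cdot\nabla_x)g^k$ is the divergence in $p$ of a sequence bounded in $L^2_{\rm loc}$. In this situation, the averaging lemma of \cite{DL}, see also \cite{Rein}, states that $\int g^k\varphi\,dp$ is relatively compact in $L^2_{\rm loc}$ for all $\varphi\in C_c^\infty(\RR^3)$. These averages are bounded, so the convergence holds in $L^2$ up to the boundary. We may thus pass to the limit in their product with the field.
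\end{proof}

\begin{prop}\label{Exist}
Under Hypothesis \ref{Hyp}, there exists a layered solution.
\end{prop}

\begin{proof}
We first solve the regularized system on $[0,k]$. Given $F\in C([0,k];L^2(D))$, we apply Lemma \ref{Linear} with the field $J_kF$, compute the current $j$, and set
\[
\tilde F(t)=e^{t\mathcal A}F^0-\int_0^te^{(t-s)\mathcal A}(J_kj(s),0)\,ds .
\]
Here $e^{t\mathcal A}$ is the unitary group of Maxwell's equations in the conducting vessel. The bound on the mass shows that $J_kj(s)$ stays in a compact subset of $L^2(D)$ which does not depend on $F$. Hence the map $F\mapsto\tilde F$ has a relatively compact range. It is continuous, by weak compactness and the uniqueness in Lemma \ref{Linear}. Schauder's theorem provides a fixed point. Since $\int J_kj\cdot E=\int j\cdot J_kE$, this fixed point satisfies iv) with equality.

We let $k\to\infty$ by Lemma \ref{Compact}. The continuity equation $\partial_t\rho+\dv j=0$ holds for each $k$ and passes to the limit. Together with the evolution equations in iii), it propagates the constraints from $t=0$.
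\end{proof}

\section{Solutions without dissipation}\label{SecRay}

Our goal here is the following rigidity result.

\begin{prop}\label{Rigid}
Let $(\chi_a,F)$ solve the equations in i) and iii) on the whole time axis, with $F\in L^\infty(\RR;L^2(D))$ and $\chi_a^\partial=\bar\chi_a$ almost everywhere. Then $F$ does not depend on time, and $E=-\nabla\phi$ for some $\phi\in H_0^1(D)$.
\end{prop}

In this section, we extend $F$ by zero outside $D$.

\begin{lemma}\label{Ray}
In the setting of Proposition \ref{Rigid}, for almost all $(y,\omega)\in\RR^3\times\SP$,
\begin{equation}\label{RayEq}
\int_\RR E(t,y+t\omega)\cdot\omega\,dt=0 .
\end{equation}
\end{lemma}

\begin{proof}
We fix one species and drop its index.

\textbf{Step 1.} We set $\chi=\bar\chi$ for $x\notin D$. The function $\bar\chi$ does not depend on $(t,x)$, and it is the trace of $\chi$ on the whole boundary. Hence the boundary terms cancel, and $L\chi=0$ in the sense of distributions on $\RR\times\RR^3\times\RR^3$. As $\xi$ is only a parameter, this holds for almost every fixed $\xi$. We choose such values $\xi_k\to0$. Then $\bar\chi(p,\xi_k)=\one_{\{|p|<R_k\}}$ with $R_k\to\infty$.

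\textbf{Step 2.} For $\omega\in\SP$ and $h>-R_k$, we set
\[
u_k(t,x,\omega,h)=\chi(t,x,(R_k+h)\omega,\xi_k)\in[0,1].
\]
Along a subsequence, $u_k$ converges weakly-$*$ to some $u$, and $u=\one_{\{h<0\}}$ for $x\notin D$.

Let $\varphi\in C_c^\infty(\RR\times\RR^3\times\SP\times\RR)$. We test the equation against $R_k^{-2}\varphi(t,x,p/|p|,|p|-R_k)$. On the support of this function, we have $R_k^{-2}dp=(1+o(1))\,dh\,d\omega$ and $v(p)=\omega+o(1)$, uniformly. The gradient in $p$ of $\varphi(t,x,p/|p|,|p|-R_k)$ equals $\omega\,\partial_h\varphi+O(R_k^{-1})$, and $(v\times B)\cdot\omega=0$. Since $F$ is a fixed locally integrable function, we can let $k\to\infty$, and we get
\[
\partial_tu+\omega\cdot\nabla_xu+e\,(E\cdot\omega)\,\partial_hu=0\qquad\text{in }\mathcal D'(\RR\times\RR^3\times\SP\times\RR).
\]

\textbf{Step 3.} We change variables to $y=x-t\omega$ and use Fubini's theorem, with a countable dense family of test functions in $(t,h)$. For almost all $(y,\omega)$, the function $\tilde u(t,h)=u(t,y+t\omega,\omega,h)$ solves
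\[
\partial_t\tilde u+b(t)\,\partial_h\tilde u=0,\qquad\text{where }b(t)=e\,E(t,y+t\omega)\cdot\omega .
\]
The coefficient $b$ is integrable and compactly supported. Thus $\tilde u(t,h+\int_{-\infty}^tb)$ does not depend on $t$. But $\tilde u(t,h)=\one_{\{h<0\}}$ when $|t|$ is large, because $y+t\omega\notin D$. Hence $\int_\RR b=0$, and we recall that $e\neq0$.
\end{proof}

\begin{lemma}\label{Invert}
If $E\in L^\infty(\RR;L^2(\RR^3))$ is supported in $\RR\times\bar D$ and satisfies \eqref{RayEq}, then $E$ does not depend on time.
\end{lemma}

\begin{proof}
Let $\hat E(t,k)=\int E(t,x)e^{-ik\cdot x}dx$, which is bounded, and continuous in $k$.

\textbf{Step 1.} Fix $k_0\neq0$ and a smooth function $b$ on $\SP$ vanishing near $\pm k_0/|k_0|$. We claim that
\[
I(k)=\int_\RR\hat E(t,k)\cdot\Big(\int_{\SP}b(\omega)\,\omega\,e^{itk\cdot\omega}d\omega\Big)dt
\]
vanishes at $k_0$. For $k$ near $k_0$, the phase has no critical point on the support of $b$. So the inner integral decays faster than any power of $|t|$, uniformly, and $I$ is continuous.

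Let $\zeta$ be smooth and supported near $k_0$. We multiply \eqref{RayEq} by $b(\omega)\int\zeta(k)e^{-ik\cdot y}dk$ and integrate in $(y,\omega)$. The integral in $(t,y,\omega)$ converges absolutely, since this factor decays rapidly in $y$ and $E$ has bounded support in space. Setting $x=y+t\omega$, we find $\int\zeta I\,dk=0$, whence the claim.

\textbf{Step 2.} We write $\omega=s\kappa+\sqrt{1-s^2}\,\nu$, with $\kappa=k_0/|k_0|$ and $\nu$ in the unit circle of $\kappa^\perp$, so that $d\omega=ds\,d\nu$. Given $z\in\RR^3$ and $\vartheta\in C_c^\infty((-1,1)\setminus\{0\})$, we choose
\[
b(\omega)=\vartheta(s)\Big(\frac{z\cdot\kappa}{2\pi s}+\frac{z\cdot\nu}{\pi\sqrt{1-s^2}}\Big),\qquad\text{for which}\qquad\int b(\omega)\,\omega\,d\nu=\vartheta(s)z .
\]
By Step 1, $\int\hat E(t,k_0)\big(\int\vartheta(s)e^{it|k_0|s}ds\big)dt=0$.

Now let $\theta$ be a function whose Fourier transform belongs to $C_c^\infty(\RR\setminus\{0\})$. We have just shown that the Fourier transform of $E_\theta=\int\theta(t)E(t,\cdot)\,dt$ vanishes for all large $|k|$. It is also analytic, because $E_\theta$ has compact support. Hence $E_\theta=0$. Consequently, for each $W\in L^2$, the bounded function $t\mapsto\int E(t)\cdot W$ has its spectrum in $\{0\}$. It is a bounded polynomial, and thus a constant.
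\end{proof}

\begin{proof}[Proof of Proposition \ref{Rigid}]
By Lemmas \ref{Ray} and \ref{Invert}, $E$ is static. By iii), for all $W'\in C^\infty(\bar D)$, the bounded function $t\mapsto\int B\cdot W'$ has the constant derivative $-\int E\cdot\curl W'$. This derivative must vanish. So $B$ is static and $\curl E=0$ in $\RR^3$. Thus $E=-\nabla\phi$ with $\phi\in H^1_{\rm loc}(\RR^3)$. The function $\phi$ is constant on the connected set $\RR^3\setminus\bar D$, and we take this constant to be $0$.
\end{proof}

\section{Steady states}\label{SecSteady}

\begin{defi}\label{DefSteady}
A steady state consists of functions $0\leq f_a\leq K$ on $G$ with $\int_G\gamma_af_a<\infty$, and of a field $F=(-\nabla\phi,B)$ with $\phi\in H_0^1(D)$ and $B\in L^2(D)$, such that
\begin{equation}\label{Static}
-\Delta\phi=\rho,\qquad\curl B=j,\qquad\dv B=0,\qquad B\cdot n_x=0,
\end{equation}
and such that, for all $a$ and all $\varphi\in C_c^\infty(\bar D\times\RR^3)$,
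\begin{equation}\label{SteadyV}
\int_Gf_aL_a\varphi=-\int_{\partial G}\mu_a\,\varphi\,(v_a\cdot n_x).
\end{equation}
\end{defi}

We use two classical estimates for \eqref{Static}. For $4/3\leq q<\infty$ and almost all $x\in D$,
\begin{gather}
\|F\|_{W^{1,q}}\leq C_q\big(\|\rho\|_q+\|j\|_q+\|B\|_2\big),\label{Lq}\\
|F(x)|\leq C\int_D\frac{|\rho(y)|+|j(y)|}{|x-y|^2}\,dy+C\|B\|_2 .\label{Point}
\end{gather}
The terms $\|B\|_2$ can be omitted if $D$ is simply connected.

Let us recall why. Since $\pD$ is connected, the elliptic problem $-\Delta A=j$, with $A\times n_x=0$ and $\dv A=0$ on $\pD$, is uniquely solvable. As $\dv j=0$, we have $\dv A=0$ in $D$. Hence $B-\curl A$ is the orthogonal projection of $B$ on the finite-dimensional space of smooth tangent harmonic fields, which is trivial when $D$ is simply connected. For $\phi$ and $A$, one has the $W^{2,q}$ estimates of \cite{ADN}, and the gradients of the Green kernels are bounded by $C|x-y|^{-2}$, see \cite{Sol}.

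\subsection{Regularity}

In this subsection we set $f=\sum_af_a$, $\mu=\sum_a\mu_a$ and
\[
\Theta(P)=\int_G\one_{\{\jp\geq P\}}\jp(f+\mu).
\]

\begin{prop}\label{Reg}
For each $\mathcal E>0$ there is $\epsilon_1>0$ with the following property. If a steady state satisfies $\int_G\jp f+\|F\|_2\leq\mathcal E$, and $\Theta(P)\leq\epsilon_1$ for some $P\geq2$, then $\|F\|_{W^{1,4}}\leq C(\mathcal E,P)$. In particular, the field of every steady state belongs to $W^{1,4}(D)$.
\end{prop}

\begin{proof}
The constants may depend on $\mathcal E$. For $A\subset[1,\infty)$, we set $h_A=\int_{\{\jp\in A\}}f\,dp$ and
\[
U(A)=\sup_{x}\int_D\frac{h_A(y)}{|x-y|^2}\,dy,\qquad\CM(A)=\sup_{y\in\RR^3,\,r>0}\ \frac1r\int_{D\cap B(y,r)}\int_{\{\jp\in A\}}\jp f .
\]
We write $U_Q$ and $\CM_Q$ when $A=[1,Q]$. Since $f$ and $D$ are bounded, $\CM_Q\leq CQ^4$.

\textbf{Step 1.} We show that
\begin{equation}\label{Hedberg}
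U(A)\leq CQ\,\CM(A)^{1/2}\qquad\text{if }A\subset[1,Q].
\end{equation}
The integral of $h_A$ over a ball of radius $r$ is at most $CQ^3r^3$. By \eqref{Interp} with $k=1$ and H\"older's inequality, it is also at most $C\CM(A)^{3/4}r^{3/2}$. Hence, for all $r_0>0$,
\[
U(A)\leq C\int_0^\infty\min\big(Q^3r^3,\CM(A)^{3/4}r^{3/2}\big)\frac{dr}{r^3}\leq C\big(Q^3r_0+\CM(A)^{3/4}r_0^{-1/2}\big).
\]
We choose $r_0=\CM(A)^{1/2}Q^{-2}$.

\textbf{Step 2.} We estimate the force. For any weight $w=w(\jp)\geq0$, \eqref{Point} gives
\[
\int_Gwf|F|\leq C\int_Gwf+C\int_{G\times G}w(\jp)\frac{f(x,p)f(y,p')}{|x-y|^2}.
\]
In the last integral, we integrate first over the slower of the two particles: over $(y,p')$ when $|p'|\leq|p|$, and over $(x,p)$ otherwise. With $w=\one_{[1,P]}$, this gives
\begin{equation}\label{ForceLow}
\int_G\one_{\{\jp\leq P\}}f|F|\leq C+C\int_Gf\,U_{\min(P,\jp)} .
\end{equation}
If $w$ is non-decreasing, we bound it by its value at the faster particle, and we find
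\begin{equation}\label{ForceHigh}
\int_Gwf|F|\leq C\int_Gwf\,(1+U_{\jp}).
\end{equation}

\textbf{Step 3.} Let $w\geq0$ be Lipschitz and compactly supported. Given $y$ and $r$, we set
\[
Z(x)=\frac{x-y}{\sqrt{r^2+|x-y|^2}} .
\]
Then $|Z|\leq1$, and $\nabla Z$ is a non-negative symmetric matrix, which is at least $(3r)^{-1}I$ on $B(y,r)$. We use $\varphi=w(\jp)\,p\cdot Z(x)$ in \eqref{SteadyV} and sum over $a$. Since $p\cdot v_a\geq c\jp$ for $\jp\geq2$, we get
\begin{equation}\label{Morawetz}
\frac1r\int_{D\cap B(y,r)}\int_{\{\jp\geq2\}}w\jp f\leq C\int_G(w+\jp|w'|)f|F|+C\int_Gw\jp\mu .
\end{equation}

\textbf{Step 4.} We take $w=1$ on $[1,P]$, $w=0$ on $[2P,\infty)$, and $w$ affine in between. By \eqref{Morawetz}, \eqref{ForceLow} and \eqref{Hedberg}, and since $\CM_2\leq C$, we have for all $P\geq2$
\[
\CM_P\leq C+C\int_Gf\,U_{\min(2P,\jp)}\leq C+C\CM_{2P}^{1/2}\int_G\jp f .
\]
Thus $1+\CM_P\leq C_1(1+\CM_{2P})^{1/2}$, and by iteration
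\[
1+\CM_P\leq C_1^2\big(1+C(2^kP)^4\big)^{2^{-k}}\qquad\text{for all }k\geq1 .
\]
Letting $k\to\infty$, we obtain $\CM_P\leq C$ for all $P$. Consequently $U_Q\leq CQ$ for all $Q$, and $\int_Gf|F|<\infty$ by \eqref{ForceHigh}. A cut-off argument now extends \eqref{Morawetz} to all the weights for which $w$ and $\jp w'$ are bounded.

\textbf{Step 5.} We take $w=0$ on $[1,P]$, $w=1$ on $[2P,\infty)$, and $w$ affine in between. We apply \eqref{Morawetz}, and then \eqref{ForceHigh} with the weight $\one_{[P,\infty)}$. This shows that $\CM([2P,\infty))\leq C\Theta(P)$. By \eqref{Hedberg}, we deduce the improved bound
\[
U_Q\leq CP+C\Theta(P)^{1/2}Q\qquad\text{for all }Q\geq1 .
\]

Finally, we take $w=\min(\jp,\Lambda)^8$ with $\Lambda\geq1$, and a ball $B(y,r)$ containing $D$. By \eqref{Morawetz} and \eqref{ForceHigh},
\[
\int_Gw\jp f\leq C+CP\int_Gwf+C\Theta(P)^{1/2}\int_Gw\jp f ,
\]
where all the terms are finite and $C$ does not depend on $\Lambda$. If $\epsilon_1$ is small enough, the last term is at most one quarter of the left-hand side. So is the part of the second term where $\jp\geq4CP$, and the remaining part is bounded in terms of $P$. Letting $\Lambda\to\infty$, we get $\int_G\jp^9f\leq C(\mathcal E,P)$. By \eqref{Interp}, $\rho$ and $j$ are bounded in $L^4$, and \eqref{Lq} concludes the proof. The last assertion follows because $\Theta(P)\to0$ as $P\to\infty$.
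\end{proof}

\subsection{Trapped particles}

Let $F=(-\nabla\phi,B)\in W^{1,4}(D)\subset C(\bar D)$ be a static field, with $\phi=0$ on $\pD$. We extend it to a compactly supported field in $W^{1,4}(\RR^3)$. The vector field $(v_a,e_a(E+v_a\times B))$ is then bounded, divergence free and in $W^{1,1}_{\rm loc}$. By DiPerna and Lions \cite{DLode}, it has a measure preserving flow, defined almost everywhere, and the bounded solutions of $L_au=0$ in the whole space are the functions transported by this flow. This gives a meaning to $\CT_a$, up to a null set.

\begin{lemma}\label{Trap}
In this setting, the following holds.
\begin{enumerate}[a)]
\item Let $u$ be a bounded solution of $L_au=0$ on $\RR\times G$, with zero trace on the whole boundary. Then $|u|$ has the same properties, and $u(t)=0$ almost everywhere outside $\CT_a$, for all $t$.
\item The functions $f_a^\phi=\mu_ae^{-e_a\phi}$ and $\chi_a^\phi=\one_{\{\xi<f_a^\phi\}}$ solve $L_au=0$, with traces $\mu_a$ and $\bar\chi_a$.
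\item On $\CT_a$, we have $|p|\min(|p|,1)\leq C\|F\|_{L^\infty(D)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a), the extension of $u$ by zero solves the equation in the whole space. It is thus transported by the flow, and so is $|u|$. An orbit which leaves $\bar D$ is outside $\bar D$ at some rational time, so $u$ vanishes on almost every such orbit.

Point b) holds because both functions depend on $(x,p)$ only through $\gamma_a+e_a\phi$, which is of class $C^1$ and is annihilated by $L_a$.

For c), let $\delta=\|F\|_{L^\infty(D)}$. Along an orbit staying in $\bar D$, the momentum remains within $|p|/2$ of its initial value $p$ during a time $c|p|/\delta$. Meanwhile the particle moves in the direction of $p$ at a speed at least $c\min(|p|,1)$. The distance covered cannot exceed the diameter of $D$.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}

Existence is given by Proposition \ref{Exist}. We fix a layered solution and $t_k\to\infty$.

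\textbf{Step 1.} We apply Lemma \ref{Compact} to the translates $(\chi_a,F)(t_k+\cdot)$, and we call $(\chi_a^*,F_*)$ the limit. It is defined on $\RR$, it satisfies the constraints in iii), which are linear, and its free energy is at most $\CF(0)$. Since $\int_0^\infty\CD<\infty$, its dissipation vanishes. As $\alpha\geq\alpha_0$, its trace equals $\bar\chi_a$ on $\partial_+G$, and then on $\partial_-G$ by ii). By Proposition \ref{Rigid}, $F_*=(-\nabla\phi_*,B_*)$ is static, with $\phi_*\in H_0^1(D)$. This proves the convergence in a).

\textbf{Step 2.} By iii), the charge and the current of the limit equal $-\Delta\phi_*$ and $\curl B_*$ at almost all times. Let $f_a^*$ be a weak-$*$ limit point, as $T\to\infty$, of
\[
\frac1T\int_0^T\!\!\int_0^K\chi_a^*(s)\,d\xi\,ds .
\]
Then \eqref{SteadyV} holds, because the field is static. By \eqref{Kin}, no mass is lost at large momenta, so that \eqref{Static} holds too. Hence $(f_a^*,F_*)$ is a steady state, and for all $P\geq1$,
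\begin{equation}\label{LimitBounds}
\|F_*\|_2^2\leq2\CF(0),\qquad\sum_a\int_G\one_{\{\jp\geq P\}}\gamma_af_a^*\leq2\CF(0)+Ce^{-P/4}.
\end{equation}
By Proposition \ref{Reg}, $F_*\in W^{1,4}(D)$.

\textbf{Step 3.} We apply Lemma \ref{Trap} to $\chi_a^*-\chi_a^{\phi_*}$, the variable $\xi$ being a parameter. We find that $\chi_a^*(0)=\chi_a^{\phi_*}$ outside $\CT_a$. As $\chi_a^{\phi_*}$ only takes the values $0$ and $1$, for any bounded Borel set $A\subset G\setminus\CT_a$,
\[
\int_A|f_a(t_k)-f_a^{\phi_*}|\leq\int_{A\times(0,K)}\big(\chi_a(t_k)-\chi_a^{\phi_*}\big)\big(1-2\chi_a^{\phi_*}\big).
\]
The right-hand side tends to $0$ by weak-$*$ convergence. Large momenta are controlled by the kinetic energy, and b) follows. \qed

\section{Convergence to equilibrium}\label{SecEq}

For a steady state, we set $g_a=f_a-\mu_ae^{-e_a\phi}$. By Proposition \ref{Reg} and Lemma \ref{Trap}, $g_a$ is bounded and vanishes outside the bounded set $\CT_a$. Both $g_a$ and $|g_a|$ solve $L_au=0$ with zero trace. Moreover,
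\begin{equation}\label{Split}
\rho=\sum_ae_a\lambda_ae^{-e_a\phi}+\sigma,\qquad\sigma=\sum_ae_a\int g_a\,dp,\qquad j=\sum_ae_a\int v_ag_a\,dp .
\end{equation}

\subsection{Proof of Theorem \ref{Neutral}}

Consider a limiting steady state given by Theorem \ref{Main}, and set $\delta=\|F_*\|_\infty$. We may assume that $\epsilon_0\leq1$, so that \eqref{LimitBounds} provides a bound $\mathcal E$ which does not depend on the solution. It also shows that $\Theta(P)\leq\epsilon_1$ if $P$ is a large enough constant and $\epsilon_0$ is small enough. By Proposition \ref{Reg}, $\|F_*\|_{W^{1,4}}\leq C$. Since $\|F_*\|_2^2\leq2\epsilon_0$, interpolation shows that $\delta$ is as small as we wish when $\epsilon_0$ is small.

By Lemma \ref{Trap} c), $g_a$ is supported in $\{|p|\leq C\sqrt\delta\}$, and $|g_a|\leq C$. Hence $\|\sigma\|_\infty+\|j\|_\infty\leq C\delta^{3/2}$. By neutrality,
\[
\sum_ae_a\lambda_ae^{-e_a\phi_*}=\sum_ae_a\lambda_a(e^{-e_a\phi_*}-1)=-V\phi_*,\qquad\text{with }0\leq V\leq C .
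\]
So $-\Delta\phi_*+V\phi_*=\sigma$, and the maximum principle gives $\|\phi_*\|_\infty\leq C\delta^{3/2}$. Thus $\|\rho\|_\infty\leq C\delta^{3/2}$. As $D$ is simply connected, \eqref{Lq} yields $\delta\leq C\delta^{3/2}$, which forces $\delta=0$ if $\epsilon_0$ is small enough.

We have shown that $F_*=0$, and then $\CT_a$ is a null set. The limit does not depend on the subsequence, and Theorem \ref{Main} concludes the proof. \qed

\subsection{The magnetic pressure on a sphere}

From now on, $D$ is the unit ball. For a scalar or vector function $h$ on $D$ and $z\in\SP$, we set
\[
\CP h(z)=\int_D\frac{1-|x|^2}{4\pi|x-z|^3}\,h(x)\,dx .
\]
If $-\Delta u=h$ and $u=0$ on $\SP$, then $\CP h$ is the inward normal derivative of $u$. The operator $\CP$ is positive, $\CP1=1/3$, and $\int_{\SP}u\,\CP h=\int_Duh$ whenever $u$ is harmonic. In particular $\int_{\SP}\CP h=\int_Dh$ and, by the Cauchy--Schwarz inequality, $\|\CP h\|_{L^2(\SP)}\leq\|h\|_2$.

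\begin{lemma}\label{Sphere}
Let $B\in W^{1,4}(D)$ satisfy $\dv B=0$ and $B\cdot n_x=0$. Set $j=\curl B$ and assume that $\int_Dj\cdot\nabla u=0$ for all $u\in C^\infty(\bar D)$. Then $\|B\|_{L^2(\SP)}\leq\|\CP j\|_{L^2(\SP)}$.
\end{lemma}

\begin{proof}
Let $u$ be a harmonic polynomial, and let $\nabla_Su$ be its tangential gradient on $\SP$. We use the formula
\[
\int_Dj\cdot W=\int_DB\cdot\curl W+\int_{\SP}(x\times B)\cdot W .
\]
With $W=\nabla u$, it shows that $B$ is orthogonal to $x\times\nabla_Su$ in $L^2(\SP)$. The fields $\nabla_Su$ and $x\times\nabla_Su$ span a dense subspace of the tangent fields. So the trace of $B$ lies in the closure of the space of the gradients $\nabla_Su$.

We next take $W=x\times\nabla u$. Its components are harmonic, and $\curl W=-\nabla(u+x\cdot\nabla u)$ is orthogonal to $B$ in $L^2(D)$. Hence
\[
\int_{\SP}B\cdot\nabla_Su=\int_Dj\cdot W=\int_{\SP}\CP j\cdot(x\times\nabla_Su)\leq\|\CP j\|_{L^2(\SP)}\|\nabla_Su\|_{L^2(\SP)} .
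\]
The conclusion follows by letting $\nabla_Su$ tend to the trace of $B$.
\end{proof}

\subsection{Proof of Theorem \ref{Ball}}

Replacing $f$ by $e^2R^2f(Rt,Rx,p)$ and $F$ by $eRF(Rt,Rx)$, we may assume that the radius and the charge equal $1$. The density of the wall becomes $e^2\lambda R^2$, which we call $\lambda$ again, and we assume that $\lambda\leq1$. In this proof, $C$ depends only on $m$. In particular it does not depend on $K$.

The solution $\phi_\lambda$ of \eqref{PB} is radial, non-negative and superharmonic. Hence, with $\rho_\lambda=\lambda e^{-\phi_\lambda}$,
\begin{equation}\label{Outward}
x\cdot\nabla\phi_\lambda\leq0,\qquad x\cdot\nabla\rho_\lambda\geq0 .
\end{equation}
We consider any steady state, and we write $g=g_+-g_-$ with $g_\pm\geq0$ and $|g|=g_++g_-$. We set
\[
\psi=\phi-\phi_\lambda,\qquad\eta=\int g_-\,dp,\qquad\CK=\int_G(p\cdot v)\,|g| .
\]
Since $f\geq0$ and $\phi\geq0$, we have $g_-\leq\lambda M$. The function $M/(p\cdot v)$ is integrable on $\RR^3$. So, by the Cauchy--Schwarz inequality in $p$,
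\begin{equation}\label{Holes}
0\leq\eta\leq\lambda,\qquad\|\eta\|_2^2\leq C\lambda\CK .
\end{equation}

\textbf{Step 1.} We test the equation for $|g|$ against $x\cdot p$, which gives
\[
\CK+\int_G|g|\;x\cdot(-\nabla\phi+v\times B)=0 .
\]
The contribution of $\phi_\lambda$ is non-negative by \eqref{Outward}. In the other terms we write $|g|=g+2g_-$ and use \eqref{Split}. We get
\begin{equation}\label{Virial}
\CK-\int_D\sigma\,x\cdot\nabla\psi+\int_Dx\cdot(j\times B)\leq2\int_D\eta\,(|\nabla\psi|+|B|).
\end{equation}

We have $\sigma=-\Delta\psi+\rho_\lambda(1-e^{-\psi})$. By Pohozaev's identity,
\[
-\int_D\sigma\,x\cdot\nabla\psi=\frac12\|\nabla\psi\|_2^2+\frac12\int_{\SP}|\partial_n\psi|^2+\int_D(3\rho_\lambda+x\cdot\nabla\rho_\lambda)(e^{-\psi}-1+\psi),
\]
and the last term is non-negative by \eqref{Outward}. Since $j\times B=\dv(B\otimes B-\frac12|B|^2I)$ and $B\cdot n_x=0$,
\[
\int_Dx\cdot(j\times B)=\frac12\|B\|_2^2-\frac12\int_{\SP}|B|^2 .
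\]
Finally $\int_Dj\cdot\nabla u=0$ for all smooth $u$, as we see by testing the equation for $g$ against $u(x)$. So Lemma \ref{Sphere} applies, and \eqref{Virial} and Young's inequality give
\begin{equation}\label{Virial2}
\CK+\frac14\|\nabla\psi\|_2^2+\frac14\|B\|_2^2\leq8\|\eta\|_2^2+\frac12\int_{\SP}\big(|\CP j|^2-|\partial_n\psi|^2\big).
\end{equation}

\textbf{Step 2.} We bound the boundary term, using that the particles are slower than light. We set $\theta=(1+m^2)^{-1/2}<1$ and
\[
h_1=\CP\Big(\int_{\{|p|\leq1\}}g_+\,dp\Big),\qquad h_2=\CP\Big(\int_{\{|p|>1\}}g_+\,dp\Big),\qquad h_3=\CP\big(\eta+|\lambda e^{-\phi}-\rho_\lambda|\big).
\]
We have $|v|\leq\theta$ for $|p|\leq1$, and $\partial_n\psi=\CP(\sigma+\lambda e^{-\phi}-\rho_\lambda)$. Hence
\[
|\CP j|\leq\theta h_1+h_2+h_3,\qquad|\partial_n\psi-h_1-h_2|\leq h_3 .
\]
Moreover $|\lambda e^{-\phi}-\rho_\lambda|\leq\lambda\min(1,|\psi|)$, so that $h_3\leq\lambda$. It follows that
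\[
|\CP j|^2-|\partial_n\psi|^2\leq-(1-\theta^2)h_1^2+4(h_1+h_2)h_3+h_3^2\leq Ch_3^2+4\lambda h_2 .
\]
Since $p\cdot v\geq\theta$ for $|p|\geq1$, we have $\int_{\SP}h_2\leq C\CK$. By \eqref{Holes} and Poincar\'e's inequality, we also have $\int_{\SP}h_3^2\leq C\lambda\CK+C\lambda^2\|\nabla\psi\|_2^2$.

\textbf{Step 3.} Inserting these bounds and \eqref{Holes} into \eqref{Virial2}, we find
\[
\CK+\frac14\|\nabla\psi\|_2^2+\frac14\|B\|_2^2\leq C\lambda\big(\CK+\|\nabla\psi\|_2^2\big).
\]
If $\lambda\leq c(m)$ with $c(m)$ small enough, then $\CK=0$, $\psi=0$ and $B=0$. So the equilibrium is the only steady state.

It remains to check that its trapped set $\CT$ is null. This set is bounded and invariant under a measure preserving flow. The derivative of $x\cdot p$ along the flow therefore has zero integral over $\CT$. This derivative is $p\cdot v-x\cdot\nabla\phi_\lambda$, which is positive almost everywhere by \eqref{Outward}. Hence $\CT$ has measure zero, and Theorem \ref{Main} concludes the proof. \qed

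\subsection{Proof of Proposition \ref{Example}}

We use the classical ansatz based on conserved quantities, see for instance Guo and Ragazzo \cite{GR}. We index the two species by their charges $\pm1$, and we use cylindrical coordinates $(r,\theta,z)$. We look for $E=0$ and $B=\curl A$, where $A=U(r,z)(-x_2,x_1,0)$, with $U$ of class $C^1$ and $U=0$ on $\SP$.

Let $\Psi=r^2U$. The quantities $|p|$ and $\Psi\pm rp_\theta$ are annihilated by $L_\pm$. Hence, for $\kappa>0$, the functions
\[
f_\pm=\mu+\kappa\,(1-|p|^2)_+\,(\Psi\pm rp_\theta-1)_+
\]
solve the Vlasov equations, and so do the indicator functions of their level sets. On the wall, $f_\pm=\mu$. The symmetry $p\mapsto-p$ shows that $\rho=0$ and that $j=\kappa J(r,\Psi)(-x_2,x_1,0)$, where
\[
J(r,\Psi)=\frac1r\int v_\theta\,(1-|p|^2)_+\big[(\Psi-1+rp_\theta)_+-(\Psi-1-rp_\theta)_+\big]\,dp .
\]
The function $J$ is continuous and non-decreasing in $\Psi$. It satisfies $0\leq J\leq J_0$, where $J_0=2\int v_\theta p_\theta(1-|p|^2)_+\,dp>0$, and $J=J_0$ for $\Psi\geq2$.

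The equation $\curl B=j$ reads
\[
-\Big(\partial_r^2+\frac3r\partial_r+\partial_z^2\Big)U=\kappa J(r,r^2U).
\]
The operator on the left is the Laplacian in the unit ball of $\RR^4\times\RR$, acting on functions of $(r,z)$. Let $\Gamma$ be its Dirichlet Green operator, and let $O=\{r>1/2,\ r^2+z^2<9/16\}$. For $\kappa$ large enough, $U_0=\kappa J_0\Gamma\one_O$ satisfies $r^2U_0\geq2$ on $O$. The sequence $U_{k+1}=\kappa\Gamma J(r,r^2U_k)$ is then non-decreasing, and it is bounded by $\kappa J_0\Gamma1$. Its limit $U$ is a $C^1$ solution, for which $j\neq0$ and thus $B\neq0$.

With $K\geq\max f_\pm$, $\chi_\pm=\one_{\{\xi<f_\pm\}}$ and $\chi_\pm^\partial=\bar\chi_\pm$, all the conditions of Definition \ref{DefSol} are satisfied, with $\CD=0$. \qed

\end{document}
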